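\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Zl}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Tr}{{\mathrm{Tr}\,}}

\begin{document}

\title{\bf Stability of Matter in Quantum Electrodynamics\\
for All Charges, Uniformly in the Ultraviolet Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonrelativistic electrons with spin, coupled to the quantized
radiation field and to arbitrarily many nuclei (the Pauli-Fierz model). If
the magnetic field is classical, this system collapses unless the fine
structure constant $\alpha$ and the product $Z\alpha^2$ are small, where $Z$
is the largest nuclear charge. For the quantized field and large charges the
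known lower bound on the energy diverges with the ultraviolet cutoff, as the
classical collapse would suggest. We prove that the quantized field does not
permit the collapse. For {\it every} $Z$ and $\alpha$ the energy of $N$
electrons is at least $-Cmc^2N$, with $C$ {\it independent of the cutoff}.
Up to an error of the same kind, the Coulomb energy is bounded by an
arbitrarily small multiple of the Hamiltonian of free electrons and photons.
This also gives upper bounds on the binding energy, with no restriction on
$Z$ or $\alpha$.
\end{abstract}

\section{Introduction} \label{intro}

A theory of electrons, nuclei and radiation has to be stable, which means
that the energy of $N$ electrons should be bounded below by a constant times
$-N$. Nonrelativistic quantum electrodynamics can be written down only with
an ultraviolet cutoff $\Lambda$, so one also wants the constant not to depend
on $\Lambda$. For electrons without spin both demands are met, because the
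diamagnetic inequality allows one to discard the field. Real electrons have
the Pauli kinetic energy $[\sigma\cdot(p+\sqrt\alpha A)]^2/2m$, and then the
field cannot be discarded.

The obstacle is that the Pauli operator has {\it zero modes} \cite{LY}. An
electron in a zero mode has no kinetic energy. Its Coulomb energy and the
energy of the magnetic field both scale like an inverse length, so the larger
of the two wins at short distances. If the field is classical, a single atom
therefore collapses when $Z\alpha^2$ is large \cite{FLL,LY}, and bulk matter
is unstable when $\alpha$ is large \cite{LL86}. If both numbers are small,
matter is stable \cite{F,LLS}.

For the quantized field, stability was proved by Bugliaro, Fr\"ohlich and
Graf \cite{BFG} for small charges, and by Fefferman, Fr\"ohlich and Graf
\cite{FFG} for all $Z$ and $\alpha$. These lower bounds tend to $-\infty$
linearly in $\Lambda$. Lieb and Loss \cite{LL99} announced that for small
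$\alpha$ the positive self-energy of the electrons outweighs this divergence.
For large charges the expectation has been that the classical collapse
returns as the cutoff is removed. Bounds on $Z$ and $\alpha$ are described as
necessary for stability in \cite[Sect.~1]{LL02} and, in the absence of a
cutoff, in \cite[Sect.~2]{LL05}. The estimate of the Pauli-Fierz binding
energy in \cite{LL02} is proved only under such a restriction.

We show here that no restriction is needed. {\it With the quantized field
there is no critical nuclear charge and no critical $\alpha$}: matter is
stable for all charges, with a constant that does not depend on $\Lambda$.
The classical and the quantized theory are thus qualitatively different.

The physical reason is that a zero mode requires a finely tuned field, and a
quantized field can be finely tuned only at a large cost in electric energy.
The proof rests on two facts.\\
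\noindent $\bullet$ No zero mode is insensitive to the photons. If
$\sigma\cdot(p+A)\psi=0$ and we move $A$ in the direction of its own curl,
the eigenvalue changes, formally, at the rate
$(\psi,\sigma\cdot B\,\psi)=-\|(p+A)\psi\|^2<0$.\\
\noindent $\bullet$ The fields that carry a sensitive, approximate zero mode
form a thin set, and the uncertainty principle keeps the field out of thin
sets.\\
\noindent The work lies in making this local and uniform in $N$. Zero is
embedded in the continuous spectrum, and approximate zero modes have no
useful decay. Moreover, $B$ itself is not a permitted variation of the field,
since it has infinite energy, and localizing it produces wave numbers beyond
the cutoff.

Several ideas are borrowed. The counting estimate in Sect.~\ref{sec4} is of
the type introduced by Wegner \cite{W}. For random magnetic Schr\"odinger
operators, Erd\H os and Hasler \cite{EH} obtained such an estimate from the
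nonvanishing of the current. It is known that a generic classical field has
no zero modes \cite{BE,E}. The commutator method of Sect.~\ref{sec3} follows
\cite{LL99}, and the treatment of very short distances is in the spirit of
\cite{FFG}. We quote two substantial results, the electrostatic inequality
(\ref{baxter}) and the Lieb-Thirring inequality (\ref{ES0}).

We should say what is not proved. The self-energy diverges with $\Lambda$,
and we do not subtract all of it, so our bounds on the {\it binding} energy
still depend on $\Lambda$. We do not decide whether the mass of an electron
with spin can be renormalized. (For one spinless electron, the self-energy
and the failure of mass renormalization are treated in the recent papers
\cite{Fu1,Fu2}.) Also, one step of the proof uses compactness, so the
constant in the stability bound is not explicit.

Our units are $\hbar=c=1$. The Hamiltonian is
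\begin{equation}\label{ham}
H_N=H_N(0)+\alpha V_c ,\qquad H_N(0)=\frac{1}{2m}\T+H_f ,
\end{equation}
where $m>0$ is the bare mass and
\begin{equation}
\T=\sum_{i=1}^N D_i^2,\qquad
D_i=\sigma_i\cdot\left(p_i+\sqrt\alpha A(x_i)\right),\qquad p_i=-i\nabla_{x_i}.
\end{equation}
The vector potential and the field energy are
\begin{align}
A(x)&=\frac1{2\pi}\sum_{\tau=1}^2\int_{|k|\le\Lambda}
\frac{\varepsilon_\tau(k)}{\sqrt{|k|}}
\left(a_\tau(k)e^{ik\cdot x}+a_\tau^*(k)e^{-ik\cdot x}\right)dk ,\\
H_f&=\sum_{\tau=1}^2\int_{\R^3}|k|\,a_\tau^*(k)a_\tau(k)\,dk ,
\end{align}
with the usual polarization vectors and canonical commutation relations.
There are $K$ nuclei, with charges $0\le Z_k\le Z$, at distinct points $R_k$,
and
\begin{equation}
V_c=-\sum_{i,k}\frac{Z_k}{|x_i-R_k|}+\sum_{i<j}\frac1{|x_i-x_j|}
+\sum_{k<l}\frac{Z_kZ_l}{|R_k-R_l|}.
\end{equation}
The Hilbert space is $\wedge^N L^2(\R^3;\mathbb C^2)\otimes\mathcal F$, where
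$\mathcal F$ is the photon Fock space. Operator inequalities are meant as
quadratic forms, on vectors for which $\sum p_i^2+H_f$ has finite
expectation. The letters $C$ and $c$ denote positive constants that may
depend on $\alpha$ and $Z$, but never on $\Lambda$, $m$, $N$, $K$ or the
$R_k$. Any further dependence is shown by subscripts.

\section{Stability and Binding Energy Bounds} \label{sec2}

As in \cite{LL02}, the free ground state energy, the total ground state
energy and the binding energy are
\begin{equation}
E_0(N)=\inf\mathrm{spec}\,H_N(0),\qquad E(N)=\inf\mathrm{spec}\,H_N,\qquad
\Delta E(N)=E_0(N)-E(N).
\end{equation}

\begin{thm}[Stability for all charges]\label{main}
Let $\alpha>0$ and $Z>0$ be arbitrary and let $0<\epsilon\le1$. Then, for all
$\Lambda>0$ and $m>0$,
\begin{align}
\alpha V_c&\ge-\epsilon H_f-C_\epsilon\,\Lambda^{-1}\T , \label{mainA}\\
\alpha V_c&\ge-\epsilon H_N(0)-C_\epsilon\, mN . \label{mainB}
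\end{align}
In particular,
\begin{equation}\label{stab}
E(N)\ge-C\,mN\qquad\text{for every }\Lambda ,
\end{equation}
and $E(N)\ge c\,\Lambda N$ when $\Lambda\ge Cm$.
\end{thm}

The proof uses the electrostatic inequality and three lemmas. We state them
now and prove the lemmas in Sects.~\ref{sec3} and \ref{sec4}.

Since $V_c$ is affine in each $Z_k$, it is a convex combination of potentials
in which every charge is $0$ or $Z$. We may therefore assume that all the
charges equal $Z$, and that $K\ge1$. Let $d(x)$ be the distance from $x$ to
the nearest nucleus. Let $d_k$ be the distance from $R_k$ to the nearest
other nucleus ($d_1=\infty$ if $K=1$), and put $\W=\sum_k1/d_k$. Baxter's
inequality, in the strengthened form of Lieb and Yau
\cite[Theorem~5.4]{LS}, implies
\begin{equation}\label{baxter}
V_c\ge-(2Z+1)\sum_{i=1}^N\frac1{d(x_i)}+\frac{Z^2}{8}\,\W .
\end{equation}

A change of the unit of length multiplies $V_c$, $H_f$, $\Lambda$ and $m$ by
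a common factor, and $\T$ by the square of that factor. The lemmas are stated
in units adapted to the cutoff. For $z\in\Zl^3$ let $Q_z=z+[0,1)^3$. For a
finite set $S\subset\Zl^3$ with $|S|$ points, let $\one_S$ be the
characteristic function of $\bigcup_{z\in S}Q_z$.

\begin{lm}[Short distances]\label{short}
Let $\Lambda\le1$, $0<r\le1$, $\eta>0$, $t>0$, and put $s=r+\sqrt{r/\eta}$.
Then
\begin{equation}\label{shorteq}
\sum_i\frac{\one(d(x_i)<r)}{d(x_i)}\le\eta\,(\T+CN)+Cst\,(H_f+N)
+C\left(\frac{r^{1/2}}{\eta^{3/2}}+\frac st\right)(N+\W).
\end{equation}
\end{lm}

\begin{lm}[Self-energy]\label{self}
If $\Lambda=1$ then $N\le C(\T+H_f)$.
\end{lm}

\begin{lm}[Counting]\label{count}
Let $\Lambda=1$ and $\delta>0$. For every finite $S\subset\Zl^3$,
\begin{equation}\label{counteq}
\sum_i\one_S(x_i)\le\delta\,(H_f+|S|)+C_\delta\sum_iD_i^2 .
\end{equation}
The inequality also holds with both sums restricted to some of the electrons,
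in any state in which these electrons form groups that are confined to
disjoint regions and are antisymmetric within each group.
\end{lm}

Lemma \ref{count} is the essential one. It is false for a classical field,
because $\delta$ may be arbitrarily small and a zero mode does not contribute
to the last term.

We shall localize the electrons several times, always in the following way.
Let $\theta_\nu$ be real Lipschitz functions with $\sum_\nu\theta_\nu^2=1$.
To a state $\Psi$ we associate the vectors
$\theta_{\nu_1}(x_1)\cdots\theta_{\nu_N}(x_N)\Psi$. We say that electron $i$
carries the {\it label} $\nu_i$, and that a label is {\it occupied} if some
electron carries it. Each of these vectors is antisymmetric in the electrons
with a common label. Summing over all labelings reproduces the expectation of
$H_f$ and of any potential. By the IMS formula it increases the expectation
of $\T$ by at most $N\sup_x\sum_\nu|\nabla\theta_\nu|^2$.

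\begin{proof}[Proof of Theorem \ref{main}]
Take $\Lambda=1$. We first show that, for $L\ge1$ and $\delta>0$,
\begin{equation}\label{near}
\sum_i\one(d(x_i)\le L)\le\delta\,(H_f+N+\W)+C_{L,\delta}\,\T .
\end{equation}
The point is that $K$ does not appear on the right side. Suppose that a ball
of radius $L$ meets at most $q$ of the cubes $Q_z$. Let $L'\ge L$ be a length
to be chosen, and call nucleus $k$ {\it isolated} if $d_k\ge4L'$.

For each isolated nucleus choose $\theta_k$, equal to $1$ within distance
$L'$ of $R_k$ and vanishing beyond distance $2L'$. Complete these functions
to a partition by one more function $\theta_0$, in such a way that
$\sum|\nabla\theta_\nu|^2\le C/L'^2$. Given a labeling, let $S$ index the
cubes that come within distance $L$ of an isolated nucleus whose label is
occupied. Then $|S|\le qN$. Apply Lemma \ref{count}, with
$\delta_1=\delta/4q$, to the electrons whose label is not $0$, and sum over
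the labelings. The number of electrons within distance $L$ of an isolated
nucleus is then bounded by
\[
\frac\delta4\,(H_f+N)+C_{\delta_1}\left(\T+CN/L'^2\right).
\]
Since $\delta_1$ does not depend on $L'$, we can fix $L'$ so large that the
last term is at most $\delta N/4$.

At most $4L'\W$ nuclei are not isolated, and at most $4qL'\W$ cubes come
within distance $L$ of them. Lemma \ref{count}, with
$\delta_2=\delta/(8qL')$, bounds the number of electrons in these cubes by
$\frac\delta2(H_f+\W)+C_{\delta_2}\T$. This proves (\ref{near}).

Now let $0<\eta<1$ and write
\[
\frac1d\le\frac{\one(d<r)}d+\frac{\one(d\le1/\eta)}r+\eta .
\]
Use (\ref{shorteq}) for the first term, with $t=1$ and $r=\eta^5$. Use
(\ref{near}) for the second, with $L=1/\eta$ and $\delta=r\eta$. The result
is
\[
\sum_i\frac1{d(x_i)}\le C\eta\,(H_f+N+\W)+C_\eta\T .
\]
By Lemma \ref{self} the term $N$ can be dropped, at the price of larger
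constants. For small $\eta$ the term $\W$ is absorbed by the last term of
(\ref{baxter}), and (\ref{mainA}) follows.

Let $C_\epsilon$ be the constant in (\ref{mainA}) and put
$\Lambda_0=2C_\epsilon m/\epsilon$. If $\Lambda\ge\Lambda_0$, then
(\ref{mainA}) implies (\ref{mainB}). If $\Lambda<\Lambda_0$, choose units in
which $\Lambda_0=1$. Then $\Lambda\le1$, and $m$ is a number that depends
only on $\epsilon$, $\alpha$ and $Z$. Lemma \ref{short}, with $t=1$ and
$r=\eta^5$, gives
\[
\sum_i\frac1{d(x_i)}\le C\eta\,(\T+H_f+\W)+C_\eta N .
\]
For small $\eta$, this and (\ref{baxter}) give (\ref{mainB}).

Inequality (\ref{stab}) is (\ref{mainB}) with $\epsilon=1$. Finally, if
$\Lambda/m$ is large, (\ref{mainA}) with $\epsilon=1/2$ shows that
$H_N\ge\frac12(H_f+\Lambda^{-1}\T)$, and this is at least $c\Lambda N$ by
Lemma \ref{self}.
\end{proof}

We turn to the binding energy.

\begin{thm}[Binding energy]\label{bind}
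Let $\alpha>0$ and $Z>0$ be arbitrary. For $0<\epsilon\le1$ and all
$\Lambda$,
\begin{equation}\label{bindA}
\frac{\Delta E(N)}N\le\epsilon\,\frac{E_0(N)}N+C_\epsilon\,m .
\end{equation}
If $\Lambda\ge m$ then, in addition,
\begin{equation}\label{bindB}
\frac{\Delta E(N)}N\le C\,\Lambda^{2/3}\left(\frac{E_0(N)}N\right)^{1/3}.
\end{equation}
\end{thm}

\begin{proof}
Inequality (\ref{bindA}) is immediate from (\ref{mainB}). For (\ref{bindB})
take $\Lambda=1$, so that $m\le1$, and put $e=E_0(N)/N$. Then
$c\le e\le C/m$. The lower bound is Lemma \ref{self}. The upper bound comes
from a widely spread Slater determinant in the photon vacuum. If $m$ is
larger than some fixed $m_0$, then $e$ lies between two constants and
(\ref{bindA}) suffices.

For $m\le m_0$ use Lemma \ref{short} with $\eta=1/r$ and $t=C_1r$, so that
$s=2r$. If $C_1$ is large and $r$ is small, the term $\W$ is absorbed in
(\ref{baxter}). Since $1/d\le1/r$ where $d\ge r$, we obtain
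\[
\alpha V_c\ge-C\left(\frac{\T+N}r+r^2H_f\right)
\ge-C\left(\frac mr+r^2\right)H_N(0)-\frac{CN}r .
\]
Take $r=r_1e^{-1/3}$ with a small constant $r_1$, and then take $m_0$ small.
Since $m/r\le Cm^{2/3}/r_1$, the coefficient of $H_N(0)$ is less than $1$ in
absolute value. Hence $\Delta E(N)/N\le C(me^{4/3}+e^{1/3})\le Ce^{1/3}$.
\end{proof}

These bounds should be compared with Theorem 3.1 of \cite{LL02}. That theorem
requires $Z\alpha^2$ and $\alpha$ to be small. Its bound contains a fixed
multiple of $E_0(N)/N$ and a term proportional to $(K/N)^{1/4}\Lambda$. In
(\ref{bindA}) the multiple is as small as we please, and the second term is
gone. If we insert the estimate $E_0(N)\le C\Lambda^{3/2}m^{-1/2}N$,
announced in \cite{LL99}, then the bound of \cite{LL02} grows like
$\Lambda^{3/2}$, while (\ref{bindB}) grows like $\Lambda^{7/6}$.

Since Theorem \ref{main} is uniform in the $R_k$, the lower bounds on $E(N)$
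remain true for moving nuclei with any nonnegative kinetic energy. Since it
holds for every $m$, the bound (\ref{stab}) also applies when the bare mass
is allowed to decrease with $\Lambda$.

\section{Energy Bounds at the Cutoff Scale} \label{sec3}

In this section we collect the tools and prove Lemmas \ref{short} and
\ref{self}. From now on $\Lambda\le1$, and we write $A$ for $\sqrt\alpha A$.
Thus $B=\mathrm{curl}\,A$, $\pi=p+A$, $D=\sigma\cdot\pi$ and
$D^2=\pi^2+\sigma\cdot B$.

The operators $A(x)$ commute with one another. In the Schr\"odinger
representation $\mathcal F$ is an $L^2$ space over classical fields, and $A$
is a smooth Gaussian random field. An inequality that holds for every
classical field is then an operator inequality.

The local size of a classical field is measured by
\begin{equation}\label{b}
b(x)^2=1+\int w(x-y)|B(y)|^2dy,\qquad w(x)=(1+|x|)^{-4}.
\end{equation}
Call a smooth, divergence-free $B$ {\it admissible} if $b(0)<\infty$ and its
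Fourier transform is supported in $\{|k|\le1\}$. Almost every field is
admissible. An admissible field equals its convolution with a fixed Schwartz
function, and so
\begin{equation}\label{slow}
|\partial^\gamma B(x)|\le C_\gamma b(x),\qquad b(x)\le(1+|x-x'|)^2\,b(x').
\end{equation}

Let $G(y)$ be the annihilation part of $B(y)$, so that $B=G+G^*$, and let
\[
F(y)=\frac1{2\pi}\sum_\tau\int_{|k|\le\Lambda}\sqrt{|k|}\,
\varepsilon_\tau(k)a_\tau(k)e^{ik\cdot y}dk .
\]
The local photon energy is the operator
\begin{equation}
n(x)=\int w(x-y)\left(F(y)^*\cdot F(y)+G(y)^*\cdot G(y)\right)dy .
\end{equation}
It satisfies $n(x)\le(1+|x-x'|)^4n(x')$. By Plancherel's theorem, and because
$B^2\le4G^*\cdot G+C$,
\begin{equation}\label{n}
\sum_{z\in\Zl^3}n(z)\le C\int\left(F^*\cdot F+G^*\cdot G\right)dy\le CH_f,
\qquad b(x)^2\le C(1+n(x)).
\end{equation}
Let $X=\int g(y-x)F_\nu(y)dy$, with $g$ a Schwartz function. Schwarz's
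inequality gives
\begin{equation}\label{X}
X^*X\le C_g\,n(x),\qquad XX^*\le C_g\,(1+n(x)).
\end{equation}
The same holds with $G$ in place of $F$. In particular, (\ref{X}) applies to
$F_\nu(x)$, $\partial_\mu F_\nu(x)$ and $G_\nu(x)$.

Next we quote the uniform Lieb-Thirring inequality of Erd\H os and Solovej
\cite{ES}. For a $C^4$ field $B$, let $\ell(x)$ be the supremum of the
lengths $L$ for which at least one of the following two conditions holds on
the ball of radius $L$ about $x$:
\[
\sup|B|\le L^{-2};\qquad\qquad
L^j\sup|\nabla^jB|\le\inf|B|\quad\text{for }j=1,2,3,4 .
\]
Then, for $W\ge0$ and with a universal constant,
\begin{equation}\label{ES0}
\Tr(D^2-W)_-\le C\int\left(W^{5/2}+|B|W^{3/2}
+(|B|+\ell^{-2})\,\ell^{-1}W\right).
\end{equation}
Here $\Tr(\cdot)_-$ is the sum of the moduli of the negative eigenvalues.

For an admissible field, $(|B|+\ell^{-2})\ell^{-1}\le Cb$. Indeed, if
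$|B(x)|\le b(x)^{2/3}$, then by (\ref{slow}) the first condition holds with
$L=cb^{-1/3}$. Otherwise the second holds with $L=c|B|/b$, and the expression
is at most $C(b+b^3/|B|^3)\le Cb$. Therefore, for $\eta>0$,
\begin{equation}\label{ES}
\Tr(\eta D^2-W)_-\le C\int\left(\eta^{-3/2}W^{5/2}+\eta^{-1/2}\,b\,W^{3/2}
+b\,W\right).
\end{equation}
It will be important that the right side is linear in $b$.

\begin{proof}[Proof of Lemma \ref{short}]
Localize with functions $\theta_z$, $z\in\Zl^3$, supported in the unit balls
about the points $z$. The localization error for $\eta\T$ is $C\eta N$. Put
$U=d^{-1}\one(d<r)$, and let $k_z$ be the number of nuclei within distance
$2$ of $z$. On the unit ball about $z$, the set $\{U>v\}$ has measure at most
$C\min(1,k_zv^{-3})$. Hence, on that ball,
\[
\int U^{5/2}\le Ck_zr^{1/2},\qquad\int U^2\le Ck_z^{2/3}.
\]
Moreover, $U^{3/2}\le r^{1/2}U^2$ and $U\le rU^2$. By (\ref{ES}), the
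electrons with label $z$ satisfy
\[
\sum_{\nu_i=z}\left(U(x_i)-\eta D_i^2\right)
\le C\eta^{-3/2}r^{1/2}k_z+Cs\left(t\,b(z)^2+t^{-1}k_z^{4/3}\right).
\]
If $k_z\ge2$, the nuclei counted by $k_z$ have $d_k\le4$. The balls of radius
$d_k/2$ about them are disjoint, so $\sum d_k^3\le C$. H\"older's inequality
then gives $k_z^{4/3}\le C\sum1/d_k$, both sums being over these nuclei.

At most $N$ labels are occupied. Summing over them, we find
$\sum k_z\le\sum k_z^{4/3}\le C(N+\W)$ and, by (\ref{n}),
$\sum b(z)^2\le C(N+H_f)$. This proves (\ref{shorteq}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{self}]
Consider first one electron, with position $x$. We have
$[F_\nu(x),A_\mu(x)]=c_0\delta_{\mu\nu}$, where $c_0=2\sqrt\alpha/9\pi$, and
hence
\begin{equation}\label{comm}
\sum_\nu\sigma_\nu\,[F_\nu(x),D]
=3c_0+i\sum_{\mu,\nu}\sigma_\nu\sigma_\mu\,\partial_\mu F_\nu(x).
\end{equation}
Let $\|\Psi\|=1$ and $Y^2=(\Psi,(D^2+n(x))\Psi)$. By (\ref{X}), the norms of
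$F_\nu\Psi$ and $\partial_\mu F_\nu\Psi$ are at most $CY$, and
$\|F_\nu^*\Psi\|\le C(1+Y)$. Also,
\[
\|D\sigma_\nu\Psi\|^2\le3\|\pi\Psi\|^2\le3Y^2+3(\Psi,|B(x)|\Psi)\le C(1+Y)^2 .
\]
The expectation of (\ref{comm}) therefore gives $3c_0\le CY(1+Y)$, so
$Y\ge c$. That is,
\begin{equation}\label{onebody}
1\le C\left(D^2+n(x)\right).
\end{equation}

We cannot simply add these inequalities, because many electrons might share
the same photons. Localize to balls of radius $L\ge1$ centered at the points
$L\nu$, $\nu\in\Zl^3$, with error $CN/L^2$. Let $N_\nu$ be the number of
electrons with label $\nu$ and let $\T_\nu$ be the sum of their $D_i^2$. Let
$n_\nu$ be the sum of $n(z)$ over $|z-L\nu|\le2L$, so that
$\sum_\nu n_\nu\le CH_f$.

Inequality (\ref{ES}), with $\eta=1$ and with $W=1$ on the ball, gives
$N_\nu\le\T_\nu+C_1(L^3+n_\nu)$. If $N_\nu\ge2C_1L^3$, this implies
$N_\nu\le2\T_\nu+2C_1n_\nu$. If $N_\nu<2C_1L^3$, then (\ref{onebody}) implies
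$N_\nu\le C\T_\nu+CL^3n_\nu$. Summing over $\nu$ and over the labelings,
\[
N\le C\left(\T+N/L^2\right)+CL^3H_f ,
\]
with $C$ independent of $L$. Now choose $L$ large.
\end{proof}

\section{Bound on the Density of Zero Modes} \label{sec4}

In this section $\Lambda=1$. For a smooth classical field, $D$ is essentially
self-adjoint on $C_c^\infty(\R^3;\mathbb C^2)$ \cite{C}. For $0<\lambda\le1$
let $P_\lambda$ be the spectral projection of $D$ onto $[-\lambda,\lambda]$,
and let
\begin{equation}
\rho_\lambda(z)=\Tr\,\one_{Q_z}P_\lambda\one_{Q_z}.
\end{equation}
This is the number of approximate zero modes in the cube $Q_z$. It is a
function of the field, and thus an operator on $\mathcal F$.

\begin{thm}[Density of zero modes]\label{wegner}
For every $\delta>0$ there is a $\lambda>0$ such that, for all finite
$S\subset\Zl^3$,
\begin{equation}\label{wegnereq}
\sum_{z\in S}\rho_\lambda(z)\le\delta\,(H_f+|S|).
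\end{equation}
\end{thm}

Lemma \ref{count} follows at once. For a fixed field, Schwarz's inequality
gives
\[
\one_S\le2P_\lambda\one_SP_\lambda+2(1-P_\lambda)
\le2P_\lambda\one_SP_\lambda+2\lambda^{-2}D^2 .
\]
In either of the situations described in Lemma \ref{count}, the one-body
density matrix of the electrons concerned is at most $1$, for each fixed
field. The first term on the right therefore contributes at most
$2\sum_{z\in S}\rho_\lambda(z)$.

The proof of Theorem \ref{wegner} requires three lemmas. The first two
concern classical fields. In them we may use the Poincar\'e gauge centered at
a point $z$,
\[
A(x)=\int_0^1t\,B(z+t(x-z))\times(x-z)\,dt .
\]
By (\ref{slow}), $A$ and each of its derivatives is then bounded by $b(z)$
times a fixed polynomial in $|x-z|$.

\begin{lm}[A priori bounds]\label{apriori}
Let $B$ be admissible and $0<\lambda\le1$. Then
\begin{equation}\label{rhob}
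\rho_\lambda(z)\le C\,b(z).
\end{equation}
If $b(z)\le M$ and $\rho_\lambda(z)\ge1/M$, then the largest eigenvalue of
$P_\lambda\one_{Q_z}P_\lambda$ is at least $c_M>0$, where $c_M$ does not
depend on $\lambda$.
\end{lm}

\begin{proof}
Let $\psi$ be a unit vector in the range of $P_\lambda$, so that
$\|D\psi\|\le1$ and $\|D^2\psi\|\le1$. In the Poincar\'e gauge at $z$, local
elliptic estimates give $\|\psi\|_{H^2(Q_z)}\le Cb(z)^2$. Thus $\psi$ is
bounded and H\"older continuous on $Q_z$, with constants $Cb(z)^2$. Since
there are two spin components,
\[
\rho_\lambda(z)\le2\sup|\psi(x)|^2,
\]
where the supremum is over all such $\psi$ and all $x\in Q_z$. This has two
consequences. First, if $\rho_\lambda(z)\ge1/M$ and $b(z)\le M$, then some
$\psi$ has $|\psi(x)|^2\ge1/3M$ at a point of $Q_z$, and H\"older continuity
gives $\int_{Q_z}|\psi|^2\ge c_M$. This is the second claim. Second,
$\rho_1(z)\le Cb(z)^4$, so $\rho_1$ grows at most polynomially.

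It suffices to prove (\ref{rhob}) for $\lambda=1$. Let $0\le\theta\le1$ equal
$1$ on $Q_z$ and be supported in the $27$ cubes $Q_{z'}$ with
$|z'-z|_\infty\le1$, with $|\nabla\theta|\le2$. The operator
$\gamma=\theta P_1\theta$ satisfies $0\le\gamma\le1$ and
$\Tr D^2\gamma\le10\sum_{z'}\rho_1(z')$. Inequality (\ref{ES}), with $\eta=1$
and $W=541\cdot\one_{Q_z}$, gives
\[
541\,\rho_1(z)\le10\sum_{|z'-z|_\infty\le1}\rho_1(z')+Cb(z).
\]
Fix $z_0$ and let $\mu=\sup_z2^{-|z-z_0|_\infty}\rho_1(z)$, which is finite.
The last inequality and (\ref{slow}) give $541\mu\le540\mu+Cb(z_0)$. Hence
$\rho_1(z_0)\le\mu\le Cb(z_0)$.
\end{proof}

Let $\mathcal U$ be the set of nonzero, real, divergence-free Schwartz vector
fields whose Fourier transforms are supported in the open unit ball. These
are permitted variations of the quantized field.

\begin{lm}[Zero modes feel the photons]\label{feel}
For every $M$ there are finitely many fields $u_1,\dots,u_J\in\mathcal U$,
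and a number $\kappa>0$, with the following property. Let $B$ be admissible
with $b(0)\le M$. Let $\psi$ be a unit vector with $\|D\psi\|\le\kappa$ and
\begin{equation}\label{hyp}
\int_{Q_0}|\psi|^2\ge\frac1M,\qquad
\int\frac{b(x)}{\log(2+|x|)}\,|\psi(x)|^2dx\le M .
\end{equation}
Then $|(\psi,\sigma\cdot u_i\,\psi)|>\kappa$ for some $i\le J$.
\end{lm}

\begin{proof}
Let $u_1,u_2,\dots$ be dense in $\mathcal U$ in the supremum norm. If the
lemma is false, there are fields $B_l$ and unit vectors $\psi_l$ that satisfy
$b_l(0)\le M$ and (\ref{hyp}), such that $\|D_l\psi_l\|\to0$ and
$(\psi_l,\sigma\cdot u_i\psi_l)\to0$ for every $i$.

Use the Poincar\'e gauge at $0$ and pass to a subsequence. By (\ref{slow}),
the $B_l$ converge to an admissible $B$, locally uniformly with all
derivatives, and so do the potentials. The $\psi_l$ are bounded in
$H^1_{\rm loc}$, so they converge in $L^2_{\rm loc}$ and almost everywhere.
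The limit $\psi$ is a nonzero, square integrable, smooth solution of
$D\psi=0$. By Fatou's lemma $b\le\liminf b_l$, and (\ref{hyp}) holds in the
limit.

Let $j=\psi^*\sigma\psi$ be the current. It is integrable and $|j|=|\psi|^2$.
Since the $u_i$ vanish at infinity, $\int u\cdot j=0$ for every
$u\in\mathcal U$. Thus $k\times\hat j(k)=0$ for $|k|<1$. The equation
$D\psi=0$ implies $\mathrm{div}\,j=0$, and $\hat j$ is continuous. Therefore
\begin{equation}\label{gap}
\hat j(k)=0\qquad\text{for }|k|\le1 .
\end{equation}

We would like to conclude that $\int B\cdot j=0$, but this integral need not
converge. Let $\zeta\ge0$ be a Schwartz function with $\zeta(0)=1$ whose
Fourier transform is supported in the unit ball. For $L\ge2$ put
\[
\zeta_L(x)=\zeta(x/L),\qquad B^L(x)=B\big((1-1/L)x\big).
\]
The dilation makes room for the localization: $\zeta_LB^L$ is a Schwartz
field with Fourier support in the closed unit ball. By (\ref{gap}),
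$\int\zeta_LB^L\cdot j=0$.

From $(\pi^2+\sigma\cdot B)\psi=0$ we get the pointwise identity
$\frac12\Delta|\psi|^2=|\pi\psi|^2+B\cdot j$. Multiply it by $\zeta_L$ and
integrate by parts. (To justify this, insert a further cutoff of compact
support and remove it by monotone convergence on the term $|\pi\psi|^2$.) The
result is
\begin{equation}\label{lich}
\int\zeta_L|\pi\psi|^2=\frac12\int(\Delta\zeta_L)|\psi|^2
+\int\zeta_L\,(B^L-B)\cdot j\le\frac C{L^2}+C\,I(L),
\end{equation}
where
\[
I(L)=\int h(|x|/L)\,b(x)|\psi(x)|^2dx,\qquad h(t)=\frac t{(1+t)^3}.
\]
Here we used $|B^L(x)-B(x)|\le C(|x|/L)(1+|x|/L)^2b(x)$, which follows from
(\ref{slow}), and the rapid decay of $\zeta$.

By considering $L\le\sqrt{|x|}$ and $L\ge\sqrt{|x|}$ separately, one sees
that
\[
\int_2^\infty h(|x|/L)\,\frac{dL}{L\log L}\le\frac C{\log(2+|x|)} .
\]
By (\ref{hyp}), then, $I(L)$ is integrable with respect to $dL/(L\log L)$.
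This measure has infinite mass at infinity, so $I(L)\to0$ along some sequence
$L\to\infty$. Inequality (\ref{lich}) and Fatou's lemma now give
$\pi\psi=0$. Hence $|\psi|$ is constant, which is impossible for a nonzero
function in $L^2$.
\end{proof}

The next lemma is where the uncertainty principle enters.

\begin{lm}[Sensitive zero modes are improbable]\label{thin}
Fix $u\in\mathcal U$, $M$ and $\kappa>0$, and let $0<\lambda\le1$ and
$z\in\Zl^3$. Let $\mathcal S$ be the set of admissible fields with
$b(z)\le M$ for which there is a unit vector $\psi$ with
\[
\|D\psi\|<2\lambda\qquad\text{and}\qquad
|(\psi,\sigma\cdot u(\,\cdot-z)\,\psi)|>\kappa .
\]
Then, as operators on $\mathcal F$,
\begin{equation}\label{thineq}
\one_{\mathcal S}\le C_{u,M,\kappa}\,\lambda\,(1+n(z)).
\end{equation}
\end{lm}

\begin{proof}
We may take $z=0$. The set $\mathcal S$ is measurable, because $\psi$ can be
restricted to a countable dense subset of $C_c^\infty$. In this proof
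constants may depend on $u$, $M$ and $\kappa$. We claim that, for every $A$,
the set
\[
\Sigma=\{t\in\R:\ A+tu\in\mathcal S\}
\]
has Lebesgue measure at most $C\lambda$.

We may assume that $0\in\Sigma$, and that $A$ is in the Poincar\'e gauge at
$0$. Since $\mathrm{curl}\,u\ne0$, the condition $b(0)\le M$ confines $t$ to
an interval $|t|\le C$. For each $t\in\Sigma$ choose a vector $\psi_t$ as in
the definition of $\mathcal S$. On every ball the $H^1$ norms of the $\psi_t$
are bounded, independently of $A$, $t$ and $\lambda$. Since $u$ vanishes at
infinity, Rellich's theorem shows that the $\psi_t$ all lie in one fixed set
that is totally bounded for the seminorm $\|\,|u|\psi\|$. Thus $\Sigma$ can
be divided into at most $C$ classes, within each of which
$\|\,|u|(\psi_t-\psi_{t'})\|\le\kappa/2$.

For $t$ and $t'$ in one class we have
$|(\psi_t,\sigma\cdot u\,\psi_{t'})|\ge\kappa/2$. On the other hand, with
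$D_t=D+t\,\sigma\cdot u$,
\[
|t-t'|\,|(\psi_t,\sigma\cdot u\,\psi_{t'})|
=|(D_t\psi_t,\psi_{t'})-(\psi_t,D_{t'}\psi_{t'})|\le4\lambda .
\]
Each class therefore lies in an interval of length $8\lambda/\kappa$, and the
claim is proved.

Now split off the oscillator that belongs to $u$. That is, write
$\mathcal F=L^2(\R,dt)\otimes\mathcal F'$ and $A=tu+A'$, where $A'$ acts on
$\mathcal F'$. The generator $\partial_t$ of translations in the direction
$u$ is a constant multiple of $X-X^*$, with $X=\int u\cdot F$. By (\ref{X}),
$\|\partial_t\Psi\|^2\le C(\Psi,(1+n(0))\Psi)$. For each fixed $A'$ use the
claim, together with the one-dimensional inequality
$\sup_t|\Psi|^2\le\|\Psi\|_{L^2(dt)}\|\partial_t\Psi\|_{L^2(dt)}$. Integration
over $A'$ gives
$(\Psi,\one_{\mathcal S}\Psi)\le C\lambda\|\Psi\|\,\|\partial_t\Psi\|$, and
this implies (\ref{thineq}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{wegner}]
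We must first deal with the second condition in (\ref{hyp}). It fails if an
approximate zero mode has much weight in distant regions of strong field.
Such regions occur even in the vacuum, but there the field is only
logarithmically large. We shall show that any excess over a logarithm is paid
for by $H_f$.

Assume that $S$ is not empty, and put
\[
g(y)=\log\left(2+\mathrm{dist}(y,S)\right),\qquad
\beta(x)^2=\int w(x-y)\left(|B(y)|^2-g(y)^2\right)_+dy .
\]
Since $\log2\le g(y)\le g(x)+\log(1+|x-y|)$, we have
$b^2\le\beta^2+C_1g^2$ for some constant $C_1$.

Each component $B_\nu(y)=G_\nu+G_\nu^*$ is the coordinate of a single
oscillator. Let $\Pi$ project onto the ground state of this oscillator. For
$v\ge0$, Schwarz's inequality gives
\[
(B_\nu^2-v)_+\le2\,\Pi(B_\nu^2-v)_+\Pi+2(1-\Pi)B_\nu^2(1-\Pi)
\le Ce^{-cv}+12\,G_\nu^*G_\nu .
\]
Take $v=g(y)^2/3$, and note that $\int e^{-cg(y)^2}dy\le C|S|$. With
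(\ref{n}) we obtain
\begin{equation}\label{beta}
\sum_{z\in\Zl^3}\beta(z)^2\le C\,(H_f+|S|).
\end{equation}

Call $z'\in\Zl^3$ {\it excited} if $b(z')^2>2C_1g(z')^2$. For such a point
$b(z')^2\le2\beta(z')^2$. Define
\[
V=\sum_{z'\ \rm excited}b(z')\,\one_{Q_{z'}},\qquad
\omega(z)=\Tr\,V^{1/2}P_\lambda\one_{Q_z}P_\lambda V^{1/2}.
\]
For $z\in S$ we have $g(x)\le\log(2+|x-z|)$, and therefore
\begin{equation}\label{logbound}
\frac{b(x)}{\log(2+|x-z|)}\le C\,(1+V(x))\qquad\text{for all }x .
\end{equation}
By (\ref{rhob}) and (\ref{beta}),
\begin{equation}\label{omega}
\sum_{z\in S}\omega(z)\le\sum_{z'\ \rm excited}b(z')\rho_\lambda(z')
\le C\sum_{z'\ \rm excited}b(z')^2\le C\,(H_f+|S|).
\end{equation}

Let $M\ge1$. For a given field and a given $z\in S$, one of four cases
occurs.

(i) $b(z)>M$. Then $\rho_\lambda(z)\le Cb(z)^2/M$, by (\ref{rhob}).

(ii) $b(z)\le M$ and $\omega(z)>M^2$. Then
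$\rho_\lambda(z)\le CM\le C\omega(z)/M$.

(iii) $\rho_\lambda(z)<1/M$.

(iv) $b(z)\le M$, $\omega(z)\le M^2$ and $1/M\le\rho_\lambda(z)\le CM$.

In case (iv) let $\psi$ be a normalized eigenvector of
$P_\lambda\one_{Q_z}P_\lambda$ for its largest eigenvalue. By Lemma
\ref{apriori},
\[
\|D\psi\|\le\lambda,\qquad\int_{Q_z}|\psi|^2\ge c_M,\qquad
(\psi,V\psi)\le\omega(z)/c_M\le M^2/c_M .
\]
In view of (\ref{logbound}), the translate of $\psi$ by $-z$ satisfies
(\ref{hyp}), with $M$ replaced by some $M'\ge M$ that depends only on $M$.
Let $u_1,\dots,u_J$ and $\kappa$ be given by Lemma \ref{feel} for this $M'$.
They do not depend on $\lambda$, $z$ or $S$. If $\lambda\le\kappa$, the field
belongs to one of the sets $\mathcal S_{i,z}$, $i\le J$, that Lemma
\ref{thin} associates with $u_i$ and $z$.

In all four cases, then,
\[
\rho_\lambda(z)\le\frac CM\left(b(z)^2+\omega(z)\right)
+CM\sum_{i=1}^J\one_{\mathcal S_{i,z}} ,
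\]
where we used $b\ge1$ for case (iii). Sum over $z\in S$, and use (\ref{n}),
(\ref{omega}) and (\ref{thineq}). This gives
\[
\sum_{z\in S}\rho_\lambda(z)\le\left(\frac CM+C_M\lambda\right)(H_f+|S|).
\]
Choose first $M$ large and then $\lambda$ small.
\end{proof}

This proves Lemma \ref{count}, and with it Theorem \ref{main} and Theorem
\ref{bind}.

\end{document}
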